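\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{conj}{Conjecture (Paulin)}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Level raising and lowering with multiplicities]{Level Raising and Lowering with Multiplicities on Hilbert Eigenvarieties and the Eigencurve}
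\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Paulin conjectured that a point of the eigencurve whose Galois representation at $l\neq p$ is the parameter of a one dimensional representation lies on both a generically special and a generically principal series component. We prove this over every totally real field, for every $p$, at every point with irreducible Galois representation, and at any finite set of places simultaneously. We also describe the intersection. The monodromy on the special side and the defect of the Satake parameters on the principal series side vanish along the same cycle, with the same multiplicities. Over $\Q$ we treat the reducible points as well, and list all exceptions to the conjecture.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a totally real field, $p$ a prime and $\chi$ the $p$-adic cyclotomic character. A cuspidal Hilbert eigenform $f$ of weights at least two has two local invariants at a finite place $v\nmid p$. One is the component $\pi_{f,v}$ of its automorphic representation. The other is the restriction of its Galois representation $\rho_f$ to a decomposition group $G_v$. By work of Carayol and Taylor (\cite{Car2}, \cite{Tay}) they match under the local Langlands correspondence. As $\pi_{f,v}$ is infinite dimensional, $\rho_f|_{G_v}$ is never of the form $\eta\oplus\eta\chi$.

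In $p$-adic families it can be. Let $\E_\n$ be the cuspidal eigenvariety of tame level $\n$, and let $\E$ be the union over all $\n$. For $F=\Q$ we mean the Coleman--Mazur eigencurve. A point $x$ has a semisimple Galois representation $\rho_x$. We call $v\nmid p$ \emph{degenerate} at $x$ if
$$\rho_x|_{G_v}\cong\eta\oplus\eta\chi$$
for a character $\eta$. Paulin showed in \cite{Pau1} that, on the irreducible locus of the eigencurve, local to global compatibility can fail only at degenerate primes. In \cite{Pau2} he proposed a geometric explanation.

\begin{conj}
Let $F=\Q$, let $x\in\E_N$, and let $l\mid N$ be degenerate at $x$. Then $x$ lies on a component of $\E_N$ which is generically special at $l$ (level raising), and on one which is generically principal series at $l$ (level lowering).
\end{conj}

The main theorem of \cite{Pau2} proves this when $\rho_x$ and $\rho_x|_{G_p}$ are irreducible and the Hodge--Tate--Sen weights are $0$ and $k\notin\Z_{\le0}$. It also requires conditions on the residual representation, globally and at $p$, and an auxiliary prime in the level.

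We keep only the irreducibility of $\rho_x$, allow any $F$, and prove a more precise statement. A degenerate place $v$ gives two functions on the formal neighbourhood of $x$, defined up to units (\S2). The function $t_v$ measures how far the ratio of the Satake parameters is from the norm of $v$. The function $n_v$ is the monodromy. For a finite set $\Sigma$ of degenerate places, let $\E(\Sigma)$ be the union of the components of $\E$ through $x$ which are generically special at the places of $\Sigma$ and generically principal series at all other degenerate places. We write $\Sigma v$ for $\Sigma\cup\{v\}$. Our main result is the following.

\begin{thma}
Let $F$ be any totally real field and $p$ any prime. Let $x\in\E$ be a point with $\rho_x$ irreducible, and let $\Sigma$ be a finite set of places degenerate at $x$.
\begin{enumerate}
\item $\E(\Sigma)$ is non-empty. In particular (take $\Sigma=\emptyset$), $x$ lies on the eigenvariety whose tame level is the prime to $p$ conductor of $\rho_x$.
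\end{enumerate}
Let $v\notin\Sigma$ be degenerate at $x$. Then the following hold in the formal neighbourhood of $x$.
\begin{enumerate}
\setcounter{enumi}{1}
\item On the normalisation of $\E(\Sigma)$, the ideal of $\E(\Sigma v)$ is generated by $t_v$. On the normalisation of $\E(\Sigma v)$, the ideal of $\E(\Sigma)$ is generated by $n_v$.
\item There is an equality of cycles
$$\dv\big(t_v|_{\E(\Sigma)}\big)=\dv\big(n_v|_{\E(\Sigma v)}\big).$$
\item If $\E(\Sigma_0)$ is smooth at $x$ for one set $\Sigma_0$, then (2) holds without normalising, and every $\E(\Sigma)$ is a complete intersection at $x$.
\end{enumerate}
\end{thma}

Thus $r$ degenerate places force at least $2^r$ components through $x$. On the eigencurve, (3) says that the total order of vanishing of the monodromy on the special branches equals that of $t_l$ on the principal series branches.

The conjecture does not assume that $\rho_x$ is irreducible, and we settle the remaining cases too. Write a point of the eigencurve as a pair $(\rho_x,\alpha)$, where $\alpha$ is the eigenvalue of $U_p$. For an even Dirichlet character $\eps$ put
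$$x_0(\eps)=(1\oplus\eps\chi^{-1},\,1),\qquad x_2(\eps)=(\eps\oplus\chi,\,p).$$

\begin{thmb}
The level raising half of the conjecture holds at every point. The level lowering half fails if and only if $x$ is the twist, by a Dirichlet character of conductor prime to $p$, of one of the following:
\begin{enumerate}
\item $x_2(1)$, with $N$ a power of $l$;
\item $x_0(1)$, with $N$ having exactly two prime factors;
\item $x_0(\eps)$ for $\eps\ne1$, with $l$ the only prime factor of $N$ such that $\eps(l)=1$.
\end{enumerate}
Each of these cases occurs.
\end{thmb}

We do not know whether the normalisation in Theorem A(2) can always be omitted. We prove nothing about reducible points when $F\neq\Q$. At $x_0(1)$ and $x_2(1)$ we determine enough of the sets $\Sigma$ with $\E(\Sigma)\ne\emptyset$ to prove Theorem B, but not all of them.

Here is the strategy. The proof in \cite{Pau2} passes through trianguline deformation theory and an $R=T$ theorem of Emerton, which account for most of its hypotheses. We use neither. The overconvergent cohomology of a quaternion algebra ramified at $\Sigma$ gives a module $\bM(\Sigma)$ of rank one on $\E(\Sigma)$. We compute the monodromy on a Shimura curve in two ways, from the Galois representation and from the semistable reduction at $v$. The outcome is an isomorphism
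$$\bM(\Sigma)/t_v\bM(\Sigma)\cong\bM(\Sigma v)/n_v\bM(\Sigma v),$$
from which Theorem A follows quickly. Because we work in characteristic zero, the norm of $v$ is never $\pm1$, and the form of Ihara's lemma that we need comes out of the same computation.

The closest earlier results, besides \cite{Pau2}, are due to Newton. He proved level raising for definite quaternion algebras (\cite{New1}, \cite{New4}), and for the eigencurve over irreducible residual representations (\cite{New2}). In \cite{New3} he proved a form of Mazur's principle for the eigenvarieties of Shimura curves, extending a result of Emerton, together with further level raising results. These theorems concern one place at a time and assert the existence of a component. Majumdar (\cite{Maj}) found case (1) of Theorem B for $N=l$.

Our use of bad reduction descends from Mazur and Ribet (\cite{Rib}), and from Jarvis and Rajaei (\cite{Jar}, \cite{Raj}) over totally real fields. Theorem A(1) is an analogue of the theorem of Diamond and Taylor on non-optimal levels (\cite{DT}). Theorem A(3) is in the spirit of Ribet and Takahashi (\cite{RT}); see also \cite{Boy} for related statements about congruences in higher rank. At reducible points we use the method of Bella\"iche and Chenevier (\cite{BC}), and we apply the numerical criterion to an Eisenstein ideal as Wake and Wang-Erickson do in \cite{WWE}.

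\subsection*{Arrangement of the Paper}
In \S2 we describe the components through a point and define $t_v$ and $n_v$. In \S3 we construct the modules attached to quaternion algebras. In \S4 we compare them using reduction at $v$, and in \S5 we deduce Theorem A. In \S6 we study the reducible points of the eigencurve and prove Theorem B.

\section{Components of the Eigenvariety}

In this section we fix notation and recall how the local representation away from $p$ varies along a component. We work over a finite extension $E/\Q_p$, enlarged when convenient. Irreducible means absolutely, or geometrically, irreducible. The letters $u,v$ denote finite places not dividing $p$, with norms $q_u,q_v$ and inertia groups $I_u,I_v$.

A weight is a pair of continuous characters of $(\OO_F\otimes\Z_p)^\times$ whose product factors through the norm on an open subgroup. When $F=\Q$ we take the second character to be trivial, which gives the usual weight space. The space $\W$ of weights is smooth. Each of its components contains classical (locally algebraic, dominant) weights, and these accumulate Zariski densely at each of them.

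The eigenvariety $\E_\n$ (\cite{CM}, \cite{Buz2}, \cite{BH}) is formed with the operators $U_\p$ for $\p\mid p$ and $T_u,S_u$ for $u\nmid\n$. It is reduced, locally finite over $\W$, and equidimensional of dimension $\dim\W$. We call a point \emph{classical} if it comes from a cuspidal eigenform of classical weight and tame level $K_1(\n)$. Such points are Zariski dense.

There is a continuous pseudo-representation of $G_F$ on $\E_\n$, with trace $T_u$ and determinant $q_uS_u$ at an arithmetic Frobenius. By Chebotarev's theorem, omitting finitely many $T_u,S_u$ does not change $\E_\n$. If $\n\mid\n'$, then $\E_\n$ is a union of components of $\E_{\n'}$.

\begin{lem}\label{comp}
Let $Z$ be a component of $\E$. The semisimplification of $\rho_x|_{I_u}$ is independent of $x\in Z$, and one of the following holds.
\begin{enumerate}
\item All classical points of $Z$ are special at $u$, and for all $x\in Z$ the semisimplification of $\rho_x|_{G_u}$ has the form $\eta\oplus\eta\chi$.
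\item No classical point of $Z$ is special at $u$, and the monodromy at $u$ vanishes on $Z$.
\end{enumerate}
\end{lem}
\begin{proof}
This is standard (\cite{Pau1}, \cite[\S7.8]{BC}). On the dense open subset of $Z$ where $\rho_x$ is irreducible, Grothendieck's monodromy theorem gives, locally, a family of Weil--Deligne representations $(r,\sN)$. The group $r(I_u)$ is finite, so its character is constant. If $\sN$ is identically zero we are in case (2). Otherwise the pseudo-representation of $G_u$ is generically of the form $\eta+\eta\chi$, and this is a closed condition. A classical point which satisfies it is special, since it cannot be degenerate.
\end{proof}

In case (1) we call $Z$ \emph{special} at $u$. Let $x\in Z$. If $u$ is not degenerate at $x$, the classical points of $Z$ have the same inertial type and the same rank of monodromy at $u$ as $\rho_x$. If $u$ is degenerate at $x$, the inertial type is scalar, so $Z$ is either special or principal series at $u$. Hence $Z$ lies in exactly one $\E(\Sigma)$, and its classical points have tame conductor
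\begin{equation}\label{cond}
\n(\rho_x)\prod_{v\in\Sigma,\ v\nmid\n(\rho_x)}v,
\end{equation}
where $\n(\rho_x)$ is the prime to $p$ conductor of $\rho_x$.

Now suppose that $\rho_x$ is irreducible. Let $\Lambda$ be the completed local ring of $\W$ at the weight of $x$. Let $(A,\m)$ be the completed local ring of $\E_\n$ at $x$, for a sufficiently divisible $\n$. It is reduced, and finite and torsion free over $\Lambda$. By the theorem of Nyssen and Rouquier, the pseudo-representation comes from $\rho_A:G_F\to GL_2(A)$.

Let $v$ be degenerate, and let $\Phi\in G_v$ lift the geometric Frobenius. The eigenvalues of $\rho_x(\Phi)$ are distinct, with ratio $q_v$. So $\rho_A$ has a basis $e_a,e_b$ with
$$\Phi e_a=ae_a,\qquad \Phi e_b=be_b,\qquad a\equiv q_vb \pmod\m.$$
The monodromy operator satisfies $\Phi\sN\Phi^{-1}=q_v^{-1}\sN$. Since $q_v-1$ and $q_v^2-1$ are units, this forces
$$\sN e_a=n_ve_b,\qquad \sN e_b=0,\qquad t_vn_v=0,\qquad\text{where } t_v:=a-q_vb.$$
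This defines $t_v,n_v\in\m$. Twisting $\rho_A$ by a character changes them only by units.

\begin{lem}\label{tn}
On a branch of $A$ which is special at $v$ we have $t_v=0$ and $n_v\neq0$. On a principal series branch we have $n_v=0$ and $t_v\ne0$.
\end{lem}
\begin{proof}
The statements about $n_v$ follow from Lemma \ref{comp}, and $t_vn_v=0$. If both vanished on a branch, then $v$ would be degenerate on the whole component, including at its classical points.
\end{proof}

Finally, twisting by a finite order character unramified above $p$ permutes the classical points. It defines an automorphism of $\E$ which respects the degenerate places, the spaces $\E(\Sigma)$, and the ideals $(t_v)$ and $(n_v)$.

\section{Overconvergent Cohomology}

In this section $\rho_x$ is irreducible. We attach $A$-modules to quaternion algebras.

Fix an infinite place $\infty_1$. For a finite set $\Sigma$ of places prime to $p$, let $D_\Sigma$ be the quaternion algebra which is ramified at $\Sigma$, split at all other finite places, and ramified at all infinite places other than $\infty_1$. Parity decides its behaviour at $\infty_1$. With Iwahori level at $p$, it gives either a Shimura curve or a finite Shimura set, which we denote by $X$. Put $i=\dim X$. For $D_\Sigma=M_2(\Q)$ we take the open modular curve.

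By a \emph{level} we mean a pair $(K,\theta)$, where $K$ is an open subgroup of the prime to $p$ units of a maximal order and $\theta$ is a finite order character of $K$. Cohomology at level $(K,\theta)$ means the $\theta$-isotypic part of the cohomology at a small normal subgroup $K'\subset\ker\theta$. In characteristic zero, taking this part is exact. We may shrink $K'$ at auxiliary places, and we take it neat and such that its global units act trivially on the coefficients.

For a component $Z$ of $\E$, let $\pi$ be the Jacquet--Langlands transfer to $D_\Sigma$ of a classical point of $Z$, or zero if there is no transfer. Put
$$\mu(Z)=\dim\Hom_K(\theta,\pi^{p,\infty}).$$
This depends only on inertial types and monodromy. By Lemma \ref{comp} it is independent of the chosen point.

Let $\D_j$ be the Ash--Stevens module of analytic distributions, of a fixed small radius, for the tautological weight with values in $\Lambda/\m_\Lambda^j$. We use two standard facts about it (\cite{Urb}, \cite{Han}, \cite{CHJ}, \cite{JN1}).

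First, $\D_j$ has a lattice which is an inverse limit of finite modules for the monoid defining the $U_\p$. So $H^*(X,\D_j)$ is obtained from \'etale cohomology with finite coefficients by passing to the limit and inverting $p$.

Second, $H^*(X,\D_j)$ is computed by a complex of Banach spaces on which a lift of $U=\prod U_\p$ is compact. It is therefore the sum of a finite dimensional space on which $U-U(x)$ is nilpotent and a space on which $U-U(x)$ is bijective. Inside the former we take the generalised eigenspace $H^*(X,\D_j)_x$ for all the Hecke operators. This operation is exact on sequences of such modules. Put
$$\bH=\varprojlim_j H^i(X,\D_j)_x .$$

\begin{prop}\label{mod}
\begin{enumerate}
\item $H^k(X,\D_j)_x=0$ for $k\ne i$, and $\bH$ is finite free over $\Lambda$.
\item $\bH$ is an $A$-module, of rank $2^i\mu(Z)$ on each branch of a component $Z$. If $u\notin\Sigma$ and the level at $u$ is maximal with trivial character, then $T_u$ and $q_uS_u$ act as the trace and determinant of an arithmetic Frobenius.
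\item If $i=1$, then $\bH=V\otimes_A\bM$ as an $A[G_F]$-module, for an $A$-module $\bM$ with trivial Galois action. Here $V$ is the twist of $\rho_A$ by a product of powers of $\det\rho_A$ and $\chi$, depending only on sign conventions.
\end{enumerate}
\end{prop}
\begin{proof}
(1) On a curve, $H^0$ and $H^2$ with any finite coefficients are killed by $T_u^2-(q_u+1)^2S_u$ for almost all $u$. Indeed, the adelic group acts on connected components through the reduced norm, and $H^2$ is zero or dual to an $H^0$. This operator is non-zero at $x$ when $u$ is unramified and not degenerate. There are infinitely many such $u$. Otherwise Chebotarev's theorem would give $\mathrm{ad}\,\rho_x\cong1\oplus1\oplus\chi\oplus\chi^{-1}$, contradicting Schur's lemma. This proves the vanishing.

Near the weight of $x$, cohomology of bounded slope is computed by a perfect complex, compatibly with base change. After completion, the $x$-part of this complex has its fibre concentrated in degree $i$. It is therefore a finite free $\Lambda$-module in degree $i$, namely $\bH$.

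(2) The cohomology groups glue to a coherent sheaf on an eigenvariety $\mathcal X$, which is finite over a Fredholm hypersurface (\cite{Han}, \cite{JN1}). The completed stalk at $x$ is $\bH$. Let $Z$ be a component of $\mathcal X$ through $x$. By (1) it has dimension $\dim\W$, so its image is Zariski open in a component of $\W$. Hence $Z$ has a Zariski dense set of points $z$ whose weight is classical and very large compared with the slope.

At such a point the generalised eigenspace is classical, by the control theorem. For general $z$ it is cuspidal, because $\rho_x$ is irreducible, and the two refinements at each $\p$ are distinct. The Hecke operators then act on it by scalars, and it has dimension $2^i\dim\Hom_K(\theta,\pi_z^{p,\infty})$. This computes the generic rank on $Z$. It also shows that $\mathcal X$ is generically reduced along $Z$, and hence reduced at $x$ by (1).

By the interpolation theorem (\cite{Che}, \cite{JN2}), reduced components of two eigenvarieties which share such a dense set of classical points coincide. So $Z$ is a component of $\E$, and conversely every component of $\E$ with $\mu\neq0$ is a component of $\mathcal X$. The argument applies whether or not finitely many given operators $T_u,S_u$ are included in the Hecke algebra. This gives the last assertion.

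(3) The Galois action on each $H^1(X,\D_j)_x$ is continuous. By the Eichler--Shimura relation and Chebotarev's theorem, every $g\in G_F$ satisfies on $\bH$ its characteristic polynomial on $V$. By \cite{BLR}, the localisation of $\bH$ at each minimal prime of $A$ is then a direct sum of copies of $V$. As $\bH$ is torsion free, $A[G_F]$ acts through its image in $\mathrm{End}_A(V)$. That image is all of $\mathrm{End}_A(V)$, since $\rho_x$ is irreducible. Now apply Morita equivalence.
\end{proof}

When $i=0$ we put $\bM=\bH$. In both cases $\bM$ is free over $\Lambda$ and has rank $\mu(Z)$ on $Z$.

\section{Reduction at a Degenerate Place}

In this section $\rho_x$ is irreducible, and $v\notin\Sigma$ is a degenerate place at which $\rho_x$ is unramified. Write $q,t,n$ for $q_v,t_v,n_v$, and fix any level away from $v$. Let $\bM$ and $\bM'$ be the modules attached to $D_\Sigma$ and $D_{\Sigma v}$, with maximal level and trivial character at $v$. By Proposition \ref{mod} and Lemma \ref{tn}, $t$ is injective on $\bM$ and $n$ is injective on $\bM'$.

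\begin{prop}\label{key}
There is an isomorphism of $A$-modules $\bM/t\bM\cong\bM'/n\bM'$.
\end{prop}

Exactly one of the two algebras gives a curve, and we treat the two cases in turn.

\subsection{Vanishing Cycles}
Let $C$ be a curve with a regular semistable model at $v$. Let $Y$ be the geometric special fibre and $\widetilde Y$ its normalisation. Let $\mathcal L$ be a finite locally constant sheaf of $p$-power order on the model, and let $Q$ be the sum of its stalks at the singular points of $Y$. After ordering the two branches at each singular point, we have exact sequences (\cite[XIII, XV]{SGA}, \cite{Car2}, \cite{Raj})
\begin{gather}
H^0(\widetilde Y)\xrightarrow{\ \partial\ }Q\to H^1(Y)\xrightarrow{\ r\ }H^1(\widetilde Y)\to0,\label{s1}\\
0\to H^1(Y)\to H^1(C)\to Q(-1)\xrightarrow{\ \partial^*}H^2(\widetilde Y)\to H^2(C)\to 0,\label{s2}
\end{gather}
and $\ker\partial=H^0(C)$. Here $\partial$ is the difference of the restrictions along the two branches, and $\partial^*$ is the corresponding Gysin map. By the Picard--Lefschetz formula the monodromy is, up to sign, the composite
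\begin{equation}\label{PL}
\sN:H^1(C)\to Q(-1)\cong Q\to H^1(Y)\to H^1(C).
\end{equation}
The same holds for open modular curves, because the compactification is smooth along the cusps and $\mathcal L$ is tamely ramified there.

On the models below, the Hecke correspondences away from $v$, including those at $p$, are finite \'etale and preserve the ordering of the branches. So we may apply these sequences to the finite quotients of the lattice in $\D_j$ and pass to the limit. We then invert $p$, take $\theta$-isotypic parts and $x$-parts, and pass to the limit over $j$. Each step is exact. The resulting maps are $A$-linear, since $A$ is generated over $\Lambda$ by Hecke operators away from $v$. We write $\bQ$ for the module obtained from $Q$.

\subsection{The Curve is Split at $v$}
Suppose that $D_\Sigma$ gives a curve $X$, and let $C$ be the curve with Iwahori level at $v$. We use the following description (\cite{DR}, \cite{Buz1} over $\Q$, and \cite{Car1}, \cite{Jar} in general), which is equivariant for the adelic group away from $v$.
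\begin{enumerate}
\item $X$ has a smooth model, with special fibre $X_s$. The curve $C$ has a regular semistable model, whose special fibre is the union of two copies $\iota_1(X_s)$ and $\iota_2(X_s)$.
\item The singular points form the Shimura set of $D_{\Sigma v}$ with maximal level at $v$.
\item The degeneracy maps $\pi_1,\pi_2:C\to X$ and the maps $\iota_1,\iota_2$ can be normalised so that $\pi_1\iota_1=1$, $\pi_2\iota_1=\pi_1\iota_2=\mathrm{Fr}$ and $\pi_2\iota_2=\sigma$. Here $\mathrm{Fr}$ is the Frobenius morphism and $\sigma$ is the action of a central element of $F_v^\times$.
\end{enumerate}
Let $\bH=V\otimes\bM$ and $\bH_0=V\otimes\bM_0$ be the cohomology of $X$ and of $C$. We use the basis $e_a,e_b$ of \S2 for $V$. By (2) we have $\bQ=\bM'$.

By Proposition \ref{mod}(1), the $x$-parts of $H^0(\widetilde Y)$ and $H^2(\widetilde Y)$ vanish. Hence \eqref{s1}, \eqref{s2} and \eqref{PL} show that, on $\bH_0$,
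$$\im\sN=\bQ,\qquad \ker\sN=H^1(Y),\qquad r:\ker\sN/\im\sN\xrightarrow{\ \sim\ }\bH^2 .$$
On the other hand, $\sN e_a=ne_b$ and $\sN e_b=0$ give
$$\im\sN=e_b\otimes n\bM_0,\qquad\ker\sN=(e_a\otimes\bM_0[n])\oplus(e_b\otimes\bM_0).$$
The map $r$ commutes with $\Phi$, and $a-b$ is a unit. So $r$ splits into two isomorphisms, and we obtain
\begin{equation}\label{three}
r_a:\bM_0[n]\xrightarrow{\sim}\bM^2,\qquad r_b:\bM_0/n\bM_0\xrightarrow{\sim}\bM^2,\qquad \bM'\cong n\bM_0\cong\bM_0/\bM_0[n].
\end{equation}

By (3), the operator $T=\pi_{1*}\pi_2^*$ on $\bH$ satisfies $\Phi^2-T\Phi+q\sigma^*=0$. Both $T$ and $\sigma^*$ commute with $G_F$, so they come from endomorphisms of $\bM$. Applying the relation to $e_a\otimes\bM$ and to $e_b\otimes\bM$ gives $\sigma^*=ab/q$.

The map $\pi_1^*+\pi_2^*:\bH^2\to\bH_0$ is Galois equivariant and has image in $\ker\sN$. It therefore equals $1\otimes\delta$ for a map $\delta:\bM^2\to\bM_0[n]$. By (3) again,
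$$r_a\delta=\begin{pmatrix}1&a\\a&ab/q\end{pmatrix},\qquad r_b\delta=\begin{pmatrix}1&b\\b&ab/q\end{pmatrix}.$$
The first determinant is $a(b/q-a)$, which is a unit because $q^2\ne1$. Thus $\delta$ is an isomorphism onto $\bM_0[n]$. The second determinant is $bt/q$, so $r_b\delta$ has cokernel $\bM/t\bM$. Together with \eqref{three} this gives
$$\bM/t\bM\cong\bM_0/(\bM_0[n]+n\bM_0)\cong\bM'/n\bM'.$$

\subsection{The Curve is Ramified at $v$}
Suppose now that $D_{\Sigma v}$ gives a curve $C$, so that $D_\Sigma$ gives a finite set $X$. The uniformisation theorem of \v{C}erednik and Drinfeld (\cite{BoC}, \cite{Var}; see also \cite{Rib}, \cite{Raj}) provides a regular semistable model of $C$ with the following special fibre, equivariantly for the adelic group away from $v$. Its components are projective lines, indexed by two copies of $X$. Its singular points are indexed by the Shimura set of $D_\Sigma$ with Iwahori level at $v$. The two components through a singular point are given by the two degeneracy maps.

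So $H^1(\widetilde Y)=0$, and both $H^0(\widetilde Y)$ and $H^2(\widetilde Y)(1)$ give $\bM^2$. Moreover
$$\partial^*\partial=\pm\begin{pmatrix}q+1&-T_v\\-S_v^{-1}T_v&q+1\end{pmatrix}.$$
By Proposition \ref{mod}(2), the determinant is $-(a-qb)(qa-b)/ab$, a unit multiple of $t$. As $q+1$ is a unit, $\partial^*\partial$ is injective with cokernel $\bM/t\bM$.

By Proposition \ref{mod}(1), $\partial$ is injective and $\partial^*$ is surjective. On the cohomology $V\otimes\bM'$ of $C$, the monodromy is the composite
$$V\otimes\bM'\twoheadrightarrow\ker\partial^*\to\bQ/\im\partial\hookrightarrow V\otimes\bM'.$$
The middle map is injective because $\partial^*\partial$ is. Therefore
$$\ker\sN/\im\sN=\bQ/(\im\partial+\ker\partial^*)\cong\bM^2/\partial^*\partial\,\bM^2\cong\bM/t\bM.$$
Since $n$ is injective on $\bM'$, we also have $\ker\sN=e_b\otimes\bM'$ and $\im\sN=e_b\otimes n\bM'$. This completes the proof of Proposition \ref{key}.\qed

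\section{Level Raising and Level Lowering}

In this section we prove Theorem A. Let $\rho_x$ be irreducible, and let $\Sigma$ be a finite set of degenerate places. Let $A(\Sigma)=A/I(\Sigma)$ be the completed local ring of $\E(\Sigma)$ at $x$, which is zero if $\E(\Sigma)$ is empty.

We choose a level for $D_\Sigma$ as follows. At a place which is not degenerate, take the group $K_1$ of the conductor of $\rho_x$, with trivial character. At a degenerate place $u$, take the maximal compact subgroup and the character $\theta_u\circ\nrd$, where $\theta_u$ is the character of $\OO_u^\times$ corresponding to the scalar inertial type of $\rho_x$. Let $\bM(\Sigma)$ be the resulting module.

By Lemma \ref{comp} and the theory of newvectors, a component $Z$ through $x$ has $\mu(Z)=1$ if $Z\subset\E(\Sigma)$, and $\mu(Z)=0$ otherwise. So $\bM(\Sigma)$ is a faithful $A(\Sigma)$-module, free over $\Lambda$, of rank one on every branch.

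\begin{thm}\label{iso}
For every degenerate place $v\notin\Sigma$ there is an isomorphism of $A$-modules
$$\bM(\Sigma)/t_v\bM(\Sigma)\cong\bM(\Sigma v)/n_v\bM(\Sigma v).$$
\end{thm}
\begin{proof}
By the Grunwald--Wang theorem there is a finite order character $\psi$, unramified above $p$, such that $\rho_x\otimes\psi$ is unramified at $v$. Multiplication by the locally constant function $\psi\circ\nrd$ identifies $\bH$ at $x$ and level $(K,\theta)$ with $\bH$ at $x\otimes\psi$ and the twisted level. This is compatible with the twisting isomorphism of local rings. It also identifies the modules $\bM$, since on a curve $\bH\cong\bM^2$ determines $\bM$ by the Krull--Schmidt theorem. The twisted level has trivial character at $v$, so Proposition \ref{key} applies.
\end{proof}

\begin{proof}[Proof of Theorem A]
(1) As $t_v,n_v\in\m$, Theorem \ref{iso} shows that $\dim\bM(\Sigma)/\m\bM(\Sigma)$ is independent of $\Sigma$. It is non-zero for some $\Sigma$, because $x$ lies on some component. Hence it is non-zero for all $\Sigma$. The statement about the level follows from \eqref{cond}.

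(2) By Theorem \ref{iso}, $I(\Sigma v)\bM(\Sigma)\subset t_v\bM(\Sigma)$. For $f\in I(\Sigma v)$, the element $f/t_v$ of the total fraction ring of $A(\Sigma)$ thus preserves a finite faithful module. It is therefore integral over $A(\Sigma)$. Since $t_v\in I(\Sigma v)$ by Lemma \ref{tn}, the first assertion follows. The second is proved in the same way.

(3) Localise at a prime of height one. A torsion free module of rank one over a reduced one dimensional local ring is isomorphic to an ideal of finite colength. So its quotient by a non-zero divisor has the same length as the corresponding quotient of the ring. Now compare lengths in Theorem \ref{iso}.

(4) The module $\bM(\Sigma_0)$ is maximal Cohen--Macaulay of rank one over a regular local ring, so it is cyclic. By the proof of (1), every $\bM(\Sigma)$ is cyclic, so $\bM(\Sigma)\cong A(\Sigma)$. Taking annihilators in Theorem \ref{iso} gives
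$$I(\Sigma)+(t_v)=I(\Sigma v)+(n_v)=I(\Sigma)+I(\Sigma v),$$
which is (2) without normalising. In particular $A(\Sigma)/t_v=A(\Sigma v)/n_v$. A local ring is a complete intersection if and only if its quotient by a non-zero divisor in the maximal ideal is one. So this property passes from $\Sigma_0$ to every $\Sigma$.
\end{proof}

\section{The Coleman--Mazur Eigencurve}

In this section $F=\Q$ and $\Lambda=E[[w]]$, and we turn to the reducible points. Fix an even Dirichlet character $\eps$, with $p$-part $\eps_p$ and prime to $p$ conductor $M$. Write $x_0=x_0(\eps)$ and $x_2=x_2(\eps)$, and put $x_2'=(1\oplus\eps\chi,1)$. For each of these three pairs, the degenerate primes are the $l\ne p$ with $\eps(l)=1$.

Let $m_x(\Sigma)$ be the local degree at $x$ of $\E(\Sigma)$ over $\W$, which is zero if $\E(\Sigma)$ is empty. We abbreviate $m_{x_k}$ to $m_k$.

\subsection{Reducible Points}
Let $R$ be a finite set of degenerate primes, and let $X$ be the open modular curve of tame level $\Gamma_1(M)\cap\Gamma_0(\prod_{l\in R}l)$. Write $\D_{(k)}$ for the distributions of weight $k$ and character $\eps_p$.

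In every weight $H^2$ vanishes, because $X$ is affine. So does $H^0$, because a distribution on $\Z_p$ invariant under a non-trivial translation kills all polynomials. The proof of Proposition \ref{mod}(1) and (2) therefore applies at reducible points, except that $\mathcal X$ may now have Eisenstein components.

An Eisenstein series of small slope is ordinary, so these components are the ordinary Eisenstein families. They are \'etale over $\W$, and the Eichler--Shimura isomorphism counts them once where it counts cusp forms twice. One of them passes through each of $x_0$ and $x_2'$, and none through $x_2$. Put $e_x=1$ at the first two points and $e_x=0$ at the last. Then
\begin{equation}\label{count}
\dim H^1(X,\D_{(k)})_x=2\sum_{\Sigma\subset R}2^{|R|-|\Sigma|}m_x(\Sigma)+2^{|R|}e_x .
\end{equation}

The dual of $d/dz$ gives an exact sequence of finite slope parts (\cite{Bel}, \cite{Urb})
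\begin{equation}\label{theta}
0\to H^0_{\rm cl}\to H^1(X,\D_{(0)})\otimes\det\to H^1(X,\D_{(2)})\to H^1_{\rm cl}\to0 .
\end{equation}
Here $H^*_{\rm cl}$ is classical weight two cohomology with character $\eps_p$ at $p$. The twist by $\det$ sends $(\rho,\alpha)$ to $(\rho\otimes\chi,p\alpha)$, and so sends $x_0$ to $x_2$.

\begin{prop}\label{red}
A reducible point of $\E$ which has a degenerate prime is the twist of some $x_0(\eps)$ or $x_2(\eps)$ by a Dirichlet character of conductor prime to $p$.
\end{prop}
\begin{proof}
Let $x=(\psi\oplus\psi',\alpha)$ be degenerate at $l$. Then $\psi'/\psi=\eps\chi^{\pm1}$ for a character $\eps$ trivial on $G_l$. Since $l$ topologically generates an open subgroup of $\Z_p^\times$, this character has finite order. It is even because $\rho_x$ is odd.

One of the Hodge--Tate--Sen weights of $\rho_x$ is $0$, and $D_{\rm cris}(\rho_x^\vee)^{\varphi=\alpha}\ne0$ (\cite{Kis}, \cite{KPX}). After reordering and twisting we may therefore assume that $\psi=\chi^j$ and $\alpha=p^j$. Here $j\ge0$, since $\alpha$ is integral, and $0\in\{j,j\pm1\}$. This leaves $x_0$, $x_2$ and $x_2'$.

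At $x_2'$ the slope is zero. So \eqref{theta} identifies $H^1(X,\D_{(2)})_{x_2'}$ with the space of classical Eisenstein series having these eigenvalues, which has dimension $2^{|R|}$. By \eqref{count}, $m_{x_2'}(\Sigma)=0$ for all $\Sigma$. Hence $x_2'\notin\E$.
\end{proof}

\begin{prop}\label{diff}
Write $[P]=1$ if $P$ holds and $[P]=0$ otherwise. Then
$$m_2(\Sigma)-m_0(\Sigma)=[\Sigma=\emptyset]-(-1)^{|\Sigma|}[\eps=1].$$
\end{prop}
\begin{proof}
If $\eps\ne1$, the $x_2$-part of $H^0_{\rm cl}$ is zero. That of $H^1_{\rm cl}$ is spanned by the $2^{|R|}$ oldforms of the critical Eisenstein series. If $\eps=1$, then $E_2$ is not holomorphic and the constants have eigenvalues $x_2$. The two dimensions are then $1$ and $2^{|R|}-1$ respectively. Combining \eqref{count} and \eqref{theta} gives
$$\sum_{\Sigma\subset R}2^{|R|-|\Sigma|}\big(m_2(\Sigma)-m_0(\Sigma)\big)=2^{|R|}-[\eps=1].$$
This holds for every $R$, so it determines the differences by induction on $|R|$. The stated formula satisfies it.
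\end{proof}

\subsection{Deformations in Weight Zero}
Fix a finite set $\Sigma$ of degenerate primes. Put $s=|\Sigma|$ and $N=M\prod_{l\in\Sigma}l$, and let $G$ be the Galois group of the maximal extension of $\Q$ unramified outside $Np\infty$. We normalise $w$ so that the determinant near $x_0$ is $\xi=\eps\chi^{-1}\langle\chi\rangle^w$.

\begin{lem}\label{sel}
\begin{enumerate}
\item $H^1(G,\eps\chi^{-1})$ is one dimensional.
\item A class in $H^1(G,\eps^{-1}\chi)$ which is trivial on $G_p$ and unramified at $\Sigma$ is zero.
\item If $\eps=1$ and $s\le1$, a class in $H^1(G,\chi)$ which is trivial on $G_p$ is zero.
\end{enumerate}
\end{lem}
\begin{proof}
(1) We have $H^2(G,\eps^{-1}\chi^2)=0$ by the theorem of Tate and Soul\'e (\cite{Sou}). This character is even, so the Euler characteristic formula gives $H^1(G,\eps^{-1}\chi^2)=0$. It has no local invariants at finite primes, so Poitou--Tate duality gives $H^2(G,\eps\chi^{-1})=0$. As $\eps\chi^{-1}$ is odd, the Euler characteristic formula gives the claim.

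(2) Let $L$ be the field cut out by $\eps$. By Kummer theory the class lies in the $\eps$-part of $\OO_L[1/Np]^\times\otimes E$. Its valuations vanish above $p$ and $\Sigma$ by hypothesis. They vanish above $M$ because those primes do not split completely in $L$. So the class comes from units and has trivial $p$-adic logarithm. It is zero by Brumer's proof of Leopoldt's conjecture for abelian fields (\cite{Bru}).

(3) The classes of $p$ and $l$ are independent in $H^1(G_p,\chi)$, since $\log_pl\ne0$.
\end{proof}

Suppose that $x_0\in\E_N$, with completed local ring $(A,\m)$. Over the total fraction ring of $A$ there is a representation $\rho$ of $G$. It is irreducible on each branch, and ordinary at $p$.

Choose $g_0\in I_p$ with $\eps\chi^{-1}(g_0)\ne1$, and a basis in which $\rho(g_0)=\mathrm{diag}(\xi(g_0),1)$. Write $\rho=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$. Then $c$ vanishes on $G_p$, and $d|_{G_p}$ is an unramified character. Let $B$ and $C$ be the $A$-modules generated by the values of $b$ and of $c$. The following facts are in \cite[\S1.5]{BC}.
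\begin{itemize}
\item The functions $a$ and $d$ take values in $A$, and reduce to $\eps\chi^{-1}$ and $1$.
\item The modules $B$ and $C$ are finite and faithful.
\item The ideal $J=BC\subset\m$ is the smallest one modulo which $\tr\rho$ is a sum of two characters. These characters are then $a$ and $d$.
\item The entries $b$ and $c$ define injections
$$\Hom_A(B,E)\hookrightarrow H^1(G,\eps\chi^{-1}),\qquad\Hom_A(C,E)\hookrightarrow H^1(G,\eps^{-1}\chi).$$
\end{itemize}
The classes in the image of the second injection are trivial on $G_p$.

\begin{prop}\label{none}
We have $m_0(\emptyset)=0$. If $\eps=1$, then also $m_0(\{l\})=0$ for every $l$.
\end{prop}
\begin{proof}
Otherwise $x_0\in\E_N$ for the corresponding $N$. Lemma \ref{sel}(2) or (3) then gives $C=0$, although $C$ is faithful.
\end{proof}

\begin{lem}\label{cong}
Suppose that $\eps\ne1$ and $s\geq1$. Then $x_0\in\E_N$, and there is a $\Lambda$-algebra map $A\to\Lambda/w^s$ which sends $\tr\rho$ to $1+\xi$.
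\end{lem}
\begin{proof}
Families of overconvergent forms are sections of an invertible sheaf on an affinoid, so the map taking constant terms at its cusps is surjective. Take slope zero parts at tame level $N$ and complete at the weight of $x_0$. We obtain an exact sequence of finite free $\Lambda$-modules
$$0\to\mathbf S\to\mathbf F\to\mathbf C\to0,$$
where $\mathbf S$ consists of the cusp forms and $\mathbf C$ is a direct summand of the module of constant terms.

Let $\mathcal G$ be the ordinary Eisenstein family of tame level $M$ with pseudo-representation $1+\xi$. Its constant term $\frac12L_p(1-w,\eps)$ has no pole at $w=0$, because $\eps\ne1$. So $\mathcal G\in\mathbf F$. With $\mu$ now the M\"obius function, put
$$\mathcal G^\Sigma(z)=\sum_{h\mid N/M}\mu(h)\,\mathcal G(hz).$$
Consider an integer weight $k>2$ which is close to $0$ in $\W$, and a cusp with denominator $\nu$. Since $\eps$ is trivial on the primes dividing $h$, the classical formula for constant terms of Eisenstein series shows that the constant term of $\mathcal G_k(hz)$ there is $(h/(h,\nu))^{-k}$ times that of $\mathcal G_k$. So the constant term of $\mathcal G^\Sigma_k$ is that of $\mathcal G_k$ multiplied by
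$$\prod_{l\in\Sigma}\big(1-(l/(l,\nu))^{-k}\big).$$
Each factor interpolates to $0$ or to $1-\langle l\rangle^{-w}$. Hence $\mathcal G^\Sigma$ maps into $w^s\mathbf C$, and is congruent modulo $w^s$ to an element of $\mathbf S$. This element is an eigenvector in $\mathbf S/w^s\mathbf S\subset\mathbf F/w^s\mathbf F$, with first Fourier coefficient $1$. Its eigenvalues give the required map.
\end{proof}

\begin{prop}\label{all}
If $\eps\neq1$ and $\Sigma\ne\emptyset$, then $m_0(\Sigma)>0$.
\end{prop}
\begin{proof}
By Lemma \ref{cong} we are in the situation above. By Lemma \ref{sel}(1), $B$ is cyclic. After rescaling the basis we may assume that $B=A$ and $C=J$.

For $l\in\Sigma$, the group $I_l$ acts unipotently through its quotient $\Z_p(1)$. Choose $\tau_l\in I_l$ mapping to a generator, and put $y_l=c(\tau_l)$. By Lemma \ref{sel}(2) and Nakayama's lemma, the $y_l$ generate $J$.

Modulo $J$, the character $d$ is residually trivial and unramified at $p$, and hence trivial. So $a\equiv\xi$ and $U_p\equiv1$ modulo $J$. Thus $A/J=\Lambda/w^m$ for some $m$. It is finite because $J$ is faithful, and $m\ge s$ by Lemma \ref{cong}.

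Form the finite flat local $\Lambda$-algebra $\mathbb T=A\times_{A/J}\Lambda$, and let $\lambda:\mathbb T\to\Lambda$ be the second projection. Then $\ker\lambda$ is generated by the elements $(y_l,0)$, and $\lambda(\mathrm{Ann}\ker\lambda)=(w^m)$. The pair $(\tr\rho,1+\xi)$ defines a function $\mathrm{t}:G\to\mathbb T$. For an arithmetic Frobenius element $\phi_l$ put
$$h_l=l\,\mathrm t(\phi_l)^2-(l+1)^2\xi(\phi_l).$$
On each branch of $A$, either $\rho$ is unramified at $l$ or $h_l=0$. So $h_l\cdot(y_l,0)=0$. Also
$$\lambda(h_l)=(l\xi(\phi_l)-1)(\xi(\phi_l)-l),$$
which has a simple zero at $w=0$.

Lift $h_l$ to $H_l\in\Lambda[[Y_{l'}:l'\in\Sigma]]$, where $Y_{l'}\mapsto(y_{l'},0)$. We obtain a surjection
$$\Lambda[[Y_l:l\in\Sigma]]/(Y_lH_l:l\in\Sigma)\longrightarrow\mathbb T.$$
The cotangent module of the source along $Y=0$ is $\bigoplus_l\Lambda/\lambda(h_l)$, which has length $s\le m$. By the numerical criterion of Wiles and Lenstra (\cite{Len}), the surjection is an isomorphism.

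Consequently $\mathbb T/(h_l:l\in\Sigma)$ is a quotient of a regular local ring of dimension $s+1$ by $s$ elements, and has positive dimension. So all the $h_l$ vanish on some branch of $\mathbb T$. This is not the Eisenstein branch, so it lies on a component of $\E_N$. By Lemma \ref{comp} that component is special at every $l\in\Sigma$, so it lies in $\E(\Sigma)$.
\end{proof}

\subsection{Level Raising and Level Lowering on the Eigencurve}
Propositions \ref{diff}, \ref{none} and \ref{all} combine to give the following.

\begin{thm}\label{table}
Let $\Sigma$ be a finite set of primes $l\neq p$ with $\eps(l)=1$.
\begin{enumerate}
\item At $x_2(\eps)$ with $\eps\neq1$, $\E(\Sigma)$ is always non-empty.
\item At $x_0(\eps)$ with $\eps\ne1$, $\E(\Sigma)$ is non-empty if and only if $\Sigma\ne\emptyset$.
\item At $x_2(1)$, $\E(\Sigma)$ is empty if $\Sigma=\emptyset$, and non-empty if $|\Sigma|$ is odd.
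\item At $x_0(1)$, $\E(\Sigma)$ is empty if $|\Sigma|\le1$, and non-empty if $|\Sigma|$ is even and positive.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem B]
Let $x\in\E_N$, and let $R\ni l$ be the set of degenerate primes dividing $N$. By \eqref{cond}, the components of $\E_N$ through $x$ are those of the spaces $\E(\Sigma)$ with $\Sigma\subset R$.

If $\rho_x$ is irreducible, apply Theorem A(1) to $\Sigma=\{l\}$ and to $\Sigma=\emptyset$. Otherwise Proposition \ref{red} shows that $x$ is a twist of one of the points in Theorem \ref{table}, and twisting does not change which $\E(\Sigma)$ are non-empty.

For level raising take $\Sigma=\{l\}$, except at $x_0(1)$. There $x\in\E_N$ forces $|R|\ge2$, and we take $\Sigma=\{l,l'\}$ for another $l'\in R$.

Level lowering asks for a set $\Sigma\subset R\setminus\{l\}$ with $\E(\Sigma)\ne\emptyset$. By Theorem \ref{table}, in case (1) there always is one. In cases (2) and (3) there is one exactly when $|R|\ge2$, and in case (4) exactly when $|R|\ge3$. This gives the stated list. The exceptions occur because Theorem \ref{table} shows that $x_2(1)\in\E_l$, $x_0(1)\in\E_{ll'}$ and $x_0(\eps)\in\E_{Ml}$.
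\end{proof}

\end{document}
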